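\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\HH{\mathbb{H}}
\def\SL{{\sf{SL}}}
\def\PSL{{\sf{PSL}}}
\def\GL{{\sf{GL}}}
\def\SO{{\sf{SO}}}
\def\MCG{{\sf{MCG}}}
\def\Hom{{\sf{Hom}}}
\def\QF{{\sf{QF}}}
\def\tr{{\sf{tr}}}
\def\vol{{\sf{vol}}}
\def\Ext{{\sf{Ext}}}
\def\F{\mathcal{F}}
\def\J{\mathcal{J}}
\def\N{\mathcal{N}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\def\OO{\mathcal{O}}
\def\Teich{\mathcal{T}}
\numberwithin{equation}{section}

\begin{document}

\title[Dynamics, least area surfaces and character varieties]
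{Holomorphic dynamics, least area surfaces and non-liftable characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$. This paper studies the action of its mapping class group $\MCG$ on the character variety
\begin{equation}
\chi=\Hom(\pi_1(\Sigma),\PSL(2,\C))/\!/\PSL(2,\C).
\end{equation}
This variety has two connected components. One contains the quasi-Fuchsian representations, on which the action is properly discontinuous. The other consists of the representations that do not lift to $\SL(2,\C)$. Our main purpose is to prove that, in every genus, the action on this second component has dense orbits, and is ergodic on a dense open subset.

\subsection{The two components}

For $\epsilon\in\{0,1\}$, set
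$$
R_\epsilon=\Big\{(A_1,B_1,\dots,A_g,B_g)\in\SL(2,\C)^{2g}\ \Big\vert\ \prod_i[A_i,B_i]=(-1)^\epsilon I\Big\}.
$$
These varieties are irreducible, and their quotients $\chi_0$ and $\chi_1$ by conjugation and changes of signs are the components of $\chi$ (see \cite{Goldman:1988,Li}). Let $X_\epsilon\subset\chi_\epsilon$ be the set of representations with Zariski dense image in the complex algebraic group $\PSL(2,\C)$, and let $X=X_0\sqcup X_1$. Each $X_\epsilon$ is Zariski open and dense in $\chi_\epsilon$, and is a connected complex manifold of dimension $6g-6$. The group $\MCG$ preserves Goldman's holomorphic symplectic form $\omega$ on $X$, and hence a smooth measure $\vol$ of infinite mass.

\subsection{The conjectural picture}

For compact target groups, the action of $\MCG$ is ergodic on each component, by theorems of Goldman and of Pickrell and Xia \cite{Goldman:1997,Pickrell-Xia}. For $\PSL(2,\R)$, see \cite{Marche-Wolff} and the recent preprints \cite{Lin,Wan}. For $\PSL(2,\C)$, the expected picture goes back to Goldman: the action should be ergodic on $X_0\setminus\QF$, where $\QF$ is the quasi-Fuchsian space, and on $X_1$ (see the surveys \cite{Goldman:2006,Canary,CMS}). The known results concern the boundary of $\QF$. Souto and Storm proved topological transitivity on the part of this boundary made of manifolds with no conformally compact end \cite{Souto-Storm}, and Lee proved that no domain of discontinuity meets this boundary \cite{Lee}. To our knowledge, no orbit in $\chi$ was known to be dense in an open set.

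\subsection{The Cayley cubic}

When $\Sigma$ is replaced by the four-holed sphere, one obtains the family of cubic surfaces studied by Cantat and Loray \cite{Cantat-Loray}. One member of that family, the Cayley cubic, is exceptional. It is a quotient of $\C^*\times\C^*$ on which the mapping classes act by monomial maps, and this model shows that there are dense orbits \cite{Rebelo-Roeder}. Now the Cayley cubic parametrizes quadruples of matrices of trace $2$ whose product is $-I$, while the product is $+I$ for Fuchsian groups with four cusps. It is therefore the analogue of $\chi_1$. We shall see that, for closed surfaces, this sign alone forces the existence of dense orbits, without any linear model.

\subsection{The Julia set}

A {\sl curve} will be an isotopy class of essential simple closed curves on $\Sigma$. The {\sl Fatou set} $\F\subset X$ is the interior of the set of representations that send every curve to a loxodromic element, and the {\sl Julia set} is $\J=X\setminus\F$. Thus $\F$ contains $\QF$. The set $\J$ contains the unitary points of $X$ and, by the density of cusps \cite{Canary-Hersonsky}, the boundary of $\QF$.

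\begin{thmA}
Let $\Gamma$ be a finite index subgroup of $\MCG$, and let $\epsilon\in\{0,1\}$. There is a non-empty, open, $\Gamma$-invariant subset $\N_\epsilon$ of $X_\epsilon$ on which $\Gamma$ acts ergodically, and whose closure in $X_\epsilon$ is $\J\cap X_\epsilon$.
\end{thmA}

The closest earlier statement is the theorem of Rebelo and Roeder that the Julia set of each of the above cubic surfaces contains a dense orbit \cite{Rebelo-Roeder}. As in \cite{Goldman:1997,Cantat-Loray,Rebelo-Roeder}, we use Dehn twists along curves with elliptic holonomy. We also approximate flows by mapping classes that are tangent to the identity at a fixed point, in the spirit of \cite{Funar-Marche}. The passage from approximate flows to ergodicity is microlocal; this idea is borrowed from DeWitt and Dolgopyat \cite{DeWitt-Dolgopyat}.

\subsection{The Fatou set and least area surfaces}

\begin{thmB}
Every connected component of $\F$ contains a representation $\rho$ for which there is a $\rho$-equivariant immersion $\widetilde\Sigma\to\HH^3$ that has least area among all equivariant Lipschitz maps. In particular, $\F\subset X_0$.
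\end{thmB}

Least area surfaces are classically obtained by minimizing the energy over Teichm\"uller space, when the energy is proper \cite{Schoen-Yau,Sacks-Uhlenbeck,Goldman-Wentworth}. Here the representations are not known to be discrete or faithful, and $\MCG$ is not known to act properly on $\F$. We replace properness by an estimate on Poisson brackets, which comes from the equations of the cubic surfaces. True branch points are excluded by the theorem of Osserman and Gulliver, and false ones by the maximum principle.

\subsection{Volume and recurrence}

Let $\B\subset X$ be the set of representations for which all curves are loxodromic and, for each $L$, only finitely many pants decompositions have all their translation lengths at most $L$. This is a version of Bowditch's conditions \cite{Bowditch}, and $\B$ contains $\QF$. A Borel set $W$ is {\sl wandering} if $\vol(W\cap\varphi W)=0$ for all but finitely many $\varphi\in\MCG$.

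\begin{thmC}
Every wandering set is contained in $\B$ up to a set of measure zero. The set $\B$ is contained in $X_0$, and $\B/\MCG$ has finite volume. In particular, $\QF/\MCG$ has finite volume.
\end{thmC}

\subsection{Dense orbits on the non-liftable component}

By Theorem B, $X_1$ is contained in the Julia set. Together with Theorems A and C, this gives our main result.

\begin{thmD}
Let $\Sigma$ be a closed oriented surface of genus at least $2$.
\begin{enumerate}
\item Every finite index subgroup $\Gamma$ of $\MCG$ acts ergodically on a dense open subset of $\chi_1$. The points whose $\Gamma$-orbit is dense in $\chi_1$, for the Euclidean topology, form a dense $G_\delta$.
\item The component $\chi_1$ contains no wandering set of positive volume.
\item The representations that send a simple closed curve to an elliptic element of finite order are dense in $\chi_1$.
\end{enumerate}
\end{thmD}

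\begin{rem}
This establishes the conjectural picture for $\chi_1$ in its topological form, and in its measurable form outside a closed nowhere dense set. We do not prove that this closed set has measure zero. For $\chi_0$, Theorem A reduces the topological question to the equality $\F=\QF$, which we do not prove either.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Traces and twists}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section gathers the properties of trace functions and Dehn twists that we shall need. A property holds {\sl generically} if it holds on a non-empty Zariski open subset of the component $X_\epsilon$ under consideration.

\subsection{Trace functions and twist flows}\label{par:traces}

For a curve $\gamma$, write
$$
\tau_\gamma(\rho)=\tr(\rho(\gamma))^2=4\cosh^2(\lambda_\gamma/2),\qquad \ell_\gamma=\vert{\rm Re}\,\lambda_\gamma\vert.
$$
The complex length $\lambda_\gamma$ is defined up to sign and modulo $2\pi i$, and $\rho(\gamma)$ is loxodromic if and only if $\tau_\gamma\notin[0,4]$. We say that $\gamma$ is {\sl irrational at} $\rho$ if $\rho(\gamma)$ is elliptic of infinite order. This holds for all but countably many values of $\tau_\gamma$ in $(0,4)$.

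On a compact surface with boundary, the ring of $\SL(2,\C)$-characters is generated by the traces of finitely many simple loops. Applying this to $\Sigma$ minus a disk, we see that finitely many functions $\tau_\gamma$ define a finite map $\chi\to\C^r$. So their differentials generically span the cotangent space, and a subset of $\chi$ on which every $\ell_\gamma$ is bounded is relatively compact.

Denote by $\xi_h$ the Hamiltonian field of a holomorphic function $h$, so that $\xi_hh'=\{h,h'\}$, and set $\xi_\gamma=\xi_{\tau_\gamma}$. Suppose that $\tau_\gamma\neq4$. The {\sl twist flow} $\Phi_\gamma^t$, $t\in\C/2\pi i\Z$, cuts $\Sigma$ along $\gamma$ and reglues by the element of complex length $t$ that has the same axis as $\rho(\gamma)$. By a theorem of Goldman \cite{Goldman:1986}, it is the Hamiltonian flow of $\lambda_\gamma$, for a suitable normalization of $\omega$. The Dehn twist is
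\begin{equation}\label{eq:twist}
T_\gamma(\rho)=\Phi_\gamma^{\lambda_\gamma(\rho)}(\rho).
\end{equation}
Flows of disjoint curves commute. We denote by $C_\gamma(\rho)$ the intersection of the orbit of $\rho$ under $\Phi_\gamma$ with $X$. It is the whole orbit when $\rho$ is Zariski dense on a component of $\Sigma\setminus\gamma$.

\begin{lem}\label{lem:cross}
Let $\gamma$ and $\delta$ be curves with geometric intersection number $\iota>0$. For generic $\rho$, the function $\tau_\delta(\Phi^t_\gamma\rho)$ is a Laurent polynomial in $e^t$ in which $e^{\iota t}$ and $e^{-\iota t}$ both appear. In particular, $\tau_\delta$ takes every value on $C_\gamma(\rho)$, and $\{\tau_\gamma,\tau_\delta\}$ does not vanish identically on $X_\epsilon$.
\end{lem}

\begin{proof}
The curve $\gamma$ cuts $\delta$ into $\iota$ essential arcs. Each of them joins two lifts of $\gamma$ in the universal cover. Let $M_j$ be the change of basis between eigenbases for the holonomies of these two lifts. Then the trace of $\delta$ is
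$$
\pm\,\tr\prod_{j=1}^{\iota}M_j\,{\rm diag}(e^{t/2},e^{-t/2}),
$$
and its extreme coefficients are products of entries of the $M_j$. An entry of $M_j$ vanishes only if the two holonomies have a common fixed point. They both lie in the group of a pair of pants $P_j$, namely a neighborhood of the arc and of the sides of $\gamma$ on which it ends. As $X_\epsilon$ is irreducible, it suffices to find one point of $X_\epsilon$ which is Fuchsian on $P_j$.

Extend $P_j$ to a pants decomposition, and assign general positive lengths to its curves. Each pair of pants carries two irreducible representations with these lengths, distinguished by the sign of the product of the three boundary traces. One of them is Fuchsian. Any collection of such representations can be glued, and changing the choice on one pair of pants changes $\epsilon$. There are at least two pairs of pants, so we can prescribe both $\epsilon$ and the choice on $P_j$.
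\end{proof}

In particular, each $\tau_\delta$ is an open map on $X$.

\subsection{Dehn twists along irrational curves}

\begin{lem}\label{lem:irrational}
Let $\delta$ be irrational at $\rho$, and let $N\geq1$ be an integer.
\begin{enumerate}
\item If $\rho_n\to\rho$ and $\rho_n(\delta)$ is loxodromic, every point of $C_\delta(\rho)$ is the limit of a sequence $T_\delta^{k_n}\rho_n$ with $k_n\in N\Z$.
\item If $\{\tau_\delta,\tau_\gamma\}(\rho)\neq0$, there are integers $k_n\in N\Z$ such that $T_\delta^{k_n}\rho\to\rho$ and the line spanned by the Hamiltonian field of $\tau_\gamma\circ T_\delta^{k_n}$ at $\rho$ tends to $\C\,\xi_\delta(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\lambda=\lambda_\delta$. The multiples of $N\lambda(\rho)$ are dense in the circle $i\R/2\pi i\Z$. So, given $\eta>0$ and $n$ large, every point of this circle is within $\eta$ of a multiple of $N\lambda(\rho_n)$. The real part of $N\lambda(\rho_n)$ is non-zero and tends to $0$. Hence the group $N\lambda(\rho_n)\Z$ is $2\eta$-dense in $\C/2\pi i\Z$ for large $n$, and (1) follows from (\ref{eq:twist}).

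For (2), choose $k_n\to\infty$ in $N\Z$ with $k_n\lambda(\rho)\to0$ modulo $2\pi i$. Differentiating (\ref{eq:twist}), we get
$$
\frac1{k_n}\,d(\tau_\gamma\circ T_\delta^{k_n})_\rho\longrightarrow\{\lambda,\tau_\gamma\}(\rho)\,d\lambda_\rho\neq0.\qedhere
$$
\end{proof}

\subsection{The cubic surfaces}\label{par:cubic}

A {\sl handle} is an embedded one-holed torus $S\subset\Sigma$. Let $A,B\in\SL(2,\C)$ lift the holonomies of two generators of $\pi_1(S)$. Let $x$, $y$, $z$ and $k$ be the traces of $A$, $B$, $AB$ and $[A,B]$. Then $k=x^2+y^2+z^2-xyz-2$, and Goldman's formula gives
\begin{equation}\label{eq:bracket}
\{x,y\}^2=c\,(2z-xy)^2=c\left((x^2-4)(y^2-4)+4(k-2)\right)
\end{equation}
for a constant $c\neq0$. Every element of $\SL(2,\C)$ is a commutator, so every pair $(A,B)$ extends to a point of $R_0$ and to a point of $R_1$.

\begin{lem}\label{lem:cubic}
Let $S$ be a handle or a four-holed sphere. Let $\gamma$ and $\delta$ be curves in $S$ that meet $\iota=1$ or $2$ times respectively, with traces $x\neq\pm2$ and $y$. Then
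$$
y\circ\Phi_\gamma^t=y_0+ue^{\iota t/2}+ve^{-\iota t/2},
$$
where $(x^2-4)y_0$ and $(x^2-4)^2uv$ are polynomials in $x$ and in the boundary traces of $S$. For a handle, $y_0=0$ and $uv=(x^2-k-2)/(x^2-4)$.
\end{lem}

\begin{proof}
For a handle, take $A$ diagonal. Then $u$ and $v$ are the diagonal entries of $B$, and $2-k=(x^2-4)(uv-1)$.

For a four-holed sphere, the three interior traces satisfy an equation
$$
E:=x^2+y^2+z^2+xyz-c_1x-c_2y-c_3z-c_4=0,
$$
where the $c_i$ are polynomials in the boundary traces (see \cite{Cantat-Loray}). The flow parametrizes a conic $\{x={\rm const}\}$ by Laurent polynomials of degree one in $e^t$. The center of this conic is
$$
(y_0,z_0)=\frac{(c_3x-2c_2,\ c_2x-2c_3)}{x^2-4},
$$
and factoring the quadratic part $y^2+xyz+z^2$ gives $uv=E(x,y_0,z_0)/(x^2-4)$.
\end{proof}

\subsection{Normality on the Fatou set}

\begin{lem}\label{lem:normal}
Let $U$ be a component of $\F$, and let $V\subset U$ be compact.
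\begin{enumerate}
\item There is a constant $C$ such that $\vert\{\lambda_\gamma,\lambda_\delta\}\vert\leq C\ell_\gamma\ell_\delta$ on $V$ for all curves $\gamma$ and $\delta$.
\item Let $\Psi$ be the closure of $\MCG$ in the space of holomorphic maps $U\to\chi$. If $\rho\in U$, the map $\psi\mapsto\psi(\rho)$ from $\Psi$ to $\chi$ is proper. Each $\psi\in\Psi$ is a local biholomorphism on $\psi^{-1}(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
On $U$, each $\ell_\gamma$ is a positive pluriharmonic function. Harnack's inequality gives $\Vert d\lambda_\gamma\Vert\leq C\ell_\gamma$ and $\ell_\gamma\leq C\ell_\gamma(\rho)$ on $V$, with $C$ independent of $\gamma$. The first estimate gives (1). Since $\MCG$ permutes the functions $\ell_\gamma$, the second gives $\ell_\gamma\circ\psi\leq C\ell_\gamma(\psi(\rho))$ on $V$ for all $\psi\in\Psi$. Properness follows from Montel's theorem. Finally, $\psi^*\omega=\omega$ on $\psi^{-1}(X)$.
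\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant functions}\label{par:functions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $\Gamma$ is a finite index subgroup of $\MCG$, and $N\geq 1$ is an integer such that $\Gamma$ contains the $N$-th power of every Dehn twist. Our goal is to find an open subset of $X_\epsilon$ on which all $\Gamma$-invariant measurable functions are constant. We begin with one handle.

For $K\in\SL(2,\C)$ with $\tr(K)\neq2$, let $M_K$ be the set of pairs $(A,B)$ with $ABA^{-1}B^{-1}=K$. These pairs are irreducible, so the commutator map is a submersion along $M_K$, and $M_K$ is a complex manifold of dimension $3$. It is preserved by the three Dehn twists
\begin{gather*}
T_1(A,B)=(A,BA),\qquad T_2(A,B)=(AB,B),\\
T_3(A,B)=((AB)^{-1}A,\,B(AB)).
\end{gather*}

\begin{pro}\label{pro:handle}
There is a non-empty open set $\OO\subset\C^3$ with the following property. Suppose that $(\tr A,\tr B,\tr AB)\in\OO$, and let $K=[A,B]$. Then every function in $L^\infty(M_K)$ which is invariant under $T_1^N$, $T_2^N$ and $T_3^N$ is almost everywhere constant near $(A,B)$.
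\end{pro}

\subsection{Limit flows}\label{par:limit}

The manifold $M=M_{-I}$ consists of the anticommuting pairs, and is a single conjugacy class. Such a pair defines a frame
$$
(e_1,e_2,e_3)=(A,-B,AB)
$$
of $\mathfrak{sl}(2,\C)$, which is orthonormal for the form $-\frac12\tr$. Let $L_1,L_2,L_3$ be the holomorphic fields on $M$ that rotate the frame around its axes: $L_ie_j=\sum_k\varepsilon_{ijk}e_k$. They trivialize $TM$, they preserve the Haar measure, and $[L_i,L_j]=\sum_k\varepsilon_{ijk}L_k$.

Fix $p^0\in\C^3$, and consider pairs $(A_n,B_n)$ such that
\begin{equation}\label{eq:scale}
n\,(\tr A_n,\tr B_n,\tr A_nB_n)\longrightarrow p^0.
\end{equation}
After conjugation, they converge to a point $m_0\in M$. Set $K_n=[A_n,B_n]$. For any pair with traces $(x,y,z)$ and commutator $K$, the Cayley-Hamilton identity gives
\begin{equation}\label{eq:CH}
(K+I)BA=AB+BA=xB+yA+(z-xy)I.
\end{equation}
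Hence $n(K_n+I)$ tends to $Q=\sum_i p^0_i\,e_i(m_0)$. Define $p=(p_1,p_2,p_3):M\to\C^3$ by $Q=\sum_i p_ie_i$, so that $p(m_0)=p^0$.

Over any compact subset of $M$, we identify $M_{K_n}$ with $M$ by maps that tend smoothly to the identity. By (\ref{eq:CH}), the functions $n(x,y,z)$ on $M_{K_n}$ converge smoothly to $p$. Since $A^4=I-2xA+O(x^2)$, the map $T_1^4$ is the identity plus $\mp\frac2n\,p_1L_1$, up to $o(1/n)$. The same holds for $T_2$ and $T_3$. Taking iterates of order $n$, we conclude that {\sl for every real $t$, the time $t$ map of $p_iL_i$ is a limit of powers of $T_i^N$ acting on $M_{K_n}$}, in the $C^\infty$ topology on compact sets. These flows are complete and preserve the Haar measure, because $L_ip_i=0$.

\subsection{The Lie algebra}

For a holomorphic function $h$ of $p$, set $\Xi_h=\sum_i\frac{\partial h}{\partial p_i}L_i$. The relations $L_ip_j=\sum_k\varepsilon_{ijk}p_k$ give $[\Xi_h,\Xi_{h'}]=\Xi_{\{h,h'\}}$, for the Poisson bracket $\{p_i,p_j\}=\sum_k\varepsilon_{ijk}p_k$ on $\C^3$. Set
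$$
u=p_1^2,\quad v=p_2^2,\quad w=p_3^2,\quad s=p_1p_2p_3.
$$
Let $\mathfrak g$ be the {\sl real} Lie algebra generated by $u$, $v$ and $w$. The fields $p_iL_i$ generate the real Lie algebra $\{\Xi_h\,\vert\, h\in\mathfrak g\}$. Let us say that $p$ is {\sl regular} if $u$, $v$, $w$ are not real and $(u+w)(v+w)\neq0$.

\begin{lem}\label{lem:jets}
At a regular point, every holomorphic $2$-jet is the jet of an element of $\mathfrak g+\C$.
\end{lem}

\begin{proof}
We have $\{u,v\}=4s$, $\{u,s\}=2u(w-v)$ and $\{u,w-v\}=-8s$. So $\mathfrak g$ contains $\R[u]\,s$ and $u\R[u]\,(v-w)$, together with their images under cyclic permutations of $(u,v,w)$. Let $(u_0,v_0,w_0)$ be the regular point, near which $(u,v,w)$ are coordinates. Since $u_0$ is not real, real polynomials in $u$ have arbitrary complex $2$-jets at $u_0$; likewise for $v$ and $w$.

Divide all functions by $s=\sqrt{uvw}$. We obtain all jets of functions of one of the three variables. Modulo these, a $2$-jet is determined by the three mixed derivatives $(uv\,\partial_u\partial_v,\ vw\,\partial_v\partial_w,\ wu\,\partial_w\partial_u)$. For the functions $1/s$, $(u-u_0)(v-w)/s$ and $(v-v_0)(w-u)/s$, these derivatives are
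$$
\frac{1}{4s}(1,1,1),\qquad \frac{u(v+w)}{2s}(1,0,-1),\qquad \frac{v(u+w)}{2s}(-1,1,0).
$$
These three vectors form a basis of $\C^3$.
\end{proof}

\begin{lem}\label{lem:nomeasure}
Let $V$ be a connected open subset of $M$ on which $p$ is regular. There is no non-zero Radon measure on the cosphere bundle $S^*V$ which is invariant under the local flows of the three fields $p_iL_i$.
\end{lem}

\begin{proof}
Identify the real and the holomorphic cotangent bundles. Such a measure $\mu$ defines a Radon measure $\nu=\mu\otimes dr/r$ on $T^*V\setminus0$. It is invariant under dilations and under the cotangent lifts of all the fields $\Xi_h$, $h\in\mathfrak g$.

The field $\zeta=\sum_i p_iL_i$ commutes with all the $\Xi_h$. So the lifts preserve the function $\sigma(\eta)=\eta(\zeta)$, which is a submersion $T^*V\setminus0\to\C$ with connected fibers. We claim that the lifts span the real tangent spaces of these fibers. The value of a lift depends only on the $2$-jet of $h$ modulo constants, so by Lemma \ref{lem:jets} we may use any holomorphic germ $h$. The fields $\Xi_h$ span $TV$. Suppose now that $dh$ vanishes at $p(m)$, with Hessian $H$. Then $\Xi_h$ vanishes at $m$ and its linear part, in the basis $(L_i)$, is $q\mapsto H(p\times q)$. Its lift at a covector $\eta\neq0$ is the vertical vector given by the linear form $q\mapsto-\langle H\eta,p\times q\rangle$. As $H$ ranges over symmetric matrices, $H\eta$ ranges over $\C^3$. We thus get all linear forms that vanish on $\zeta$, and the claim is proved.

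The lifts also preserve the Liouville measure. Hence $\nu$ is the product of the Liouville measure by the pull-back under $\sigma$ of a positive distribution on $\C$, that is, of a Radon measure $\nu_1$. Dilation by $r$ multiplies the Liouville measure by $r^6$ and preserves $\nu$. Therefore the disk of radius $r$ has $\nu_1$-mass $c\,r^{-4}$, for some $c\geq0$. This mass is non-decreasing in $r$, so $c=0$.
\end{proof}

\subsection{Proof of proposition \ref{pro:handle}}

We use microlocal defect measures \cite{Gerard}. If $f_n$ is bounded in $L^2_{loc}(V)$ and tends weakly to $0$, there are a subsequence and a positive Radon measure $\mu$ on $S^*V$ such that
$$
\langle Pf_n,f_n\rangle\longrightarrow\int_{S^*V}{\rm symb}(P)\,d\mu
$$
for every classical pseudodifferential operator $P$ of order $0$ with compactly supported kernel.

Suppose that the proposition is false, and fix a regular $p^0$. There are pairs $(A_n,B_n)$ satisfying (\ref{eq:scale}), and bounded invariant functions $f_n$ on $M_{K_n}$ which are not almost everywhere constant near $(A_n,B_n)$. Let $V\Subset M$ be a connected open neighborhood of $m_0$ on which $p$ is regular. Normalize $f_n$ so that
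$$
\int_Vf_n=0\quad\text{and}\quad\int_V\vert f_n\vert^2=1.
$$
Let $V'\Subset M$ be a connected open neighborhood of $\overline V$ on which $p$ is still regular. By Lemma \ref{lem:jets} and Chow's theorem, each point of $V'$ is sent into $V$ by a composition of flows of the $p_iL_i$. By \S\ref{par:limit}, this composition is a limit of maps that preserve $f_n$. So $f_n$ is bounded in $L^2_{loc}(V')$. Any weak limit is invariant under the three flows, hence constant, hence zero. Thus a subsequence has a defect measure $\mu$ on $S^*V'$, and $\mu\neq0$ by the normalization.

Let $\phi$ be a small time map of one of the flows. It is a $C^\infty$ limit of maps $\phi_n$ with $f_n\circ\phi_n=f_n$. The conjugates of an operator $P$ by $\phi_n$ converge in the $L^2$ operator norm to its conjugate by $\phi$, and the Jacobians of the $\phi_n$ tend to $1$. Changing variables in $\langle Pf_n,f_n\rangle$ and passing to the limit, we find that $\mu$ is $\phi$-invariant. This contradicts Lemma \ref{lem:nomeasure}. \qed

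\subsection{From one handle to the whole surface}

Fix a handle $S$, and let $\gamma=\partial S$. Shrink $\OO$ so that the corresponding pairs generate Zariski dense groups and satisfy $k\neq\pm2$. Let $\Omega$ be the set of $\rho\in X_\epsilon$ whose restriction to $S$ has a lift with traces in $\OO$. It is open, non-empty, and invariant under $\Phi_\gamma$.

\begin{pro}\label{pro:open}
There is a non-empty open set $W\subset\Omega$, invariant under $\Phi_\gamma$, on which every $\Gamma$-invariant function $f\in L^\infty(X_\epsilon)$ is almost everywhere constant.
\end{pro}

\begin{proof}
Call a local holomorphic field $\xi$ {\sl null} if the real fields underlying $\xi$ and $i\xi$ annihilate every such $f$ in the sense of distributions.

We first show that $\xi_\gamma$ is null on $\Omega$. Lift $f$ to $R_\epsilon$, and fix the generators of the other $g-1$ handles. This fibers the preimage of $\Omega$ by open subsets of manifolds $M_K$. On almost every $M_K$, the function $f$ is invariant under the $T_i^N$. By Proposition \ref{pro:handle}, it is locally constant where the traces lie in $\OO$. The flow $\Phi_\gamma$ conjugates $(A,B)$ by the centralizer of $K$, so it is tangent to the fibers, and the claim follows from Fubini's theorem.

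Let $\D_\rho\subset T_\rho X$ be the space of values at $\rho$ of the null fields. Its dimension is lower semicontinuous. The flow $\Phi_\gamma$ preserves each $f\vert_\Omega$, so it preserves $\D$ on $\Omega$. Let $W$ be a connected component of the open subset of $\Omega$ on which $\dim\D$ is maximal. Then $W$ is $\Phi_\gamma$-invariant, and $\D$ is a holomorphic subbundle of $TW$.

Let $\delta$ be a curve that crosses $\gamma$. By Lemma \ref{lem:cross}, $W$ contains a point at which $\tau_\delta\in(0,4)$ and $\{\tau_\gamma,\tau_\delta\}\neq0$. Let $\rho$ be a nearby point at which $\delta$ is irrational, and let $k_n$ be given by Lemma \ref{lem:irrational}(2). For large $n$, $T_\delta^{k_n}\rho$ is in $\Omega$, so the Hamiltonian field of $\tau_\gamma\circ T_\delta^{k_n}$ is null near $\rho$. Hence $\xi_\delta(\rho)\in\D_\rho$. These points $\rho$ are dense in a piece of the real hypersurface $\{\tau_\delta\in\R\}$. By the identity principle, $\xi_\delta$ is a section of $\D$ on all of $W$.

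Choose finitely many curves whose fields generically span the tangent space, and apply a high power of a pseudo-Anosov class to them. The new curves have the same property, and all of them cross $\gamma$. So $\D=TW$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Julia set}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Set $\N_\epsilon=\Gamma\cdot W$. By Proposition \ref{pro:open}, $\Gamma$ acts ergodically on this open set. Let $Z$ be its closure in $X_\epsilon$. To obtain Theorem A, we must show that $Z=\J\cap X_\epsilon$.

Given a curve $\delta$, every point of $Z$ is a limit of points of $\N_\epsilon$ at which $\delta$ is loxodromic. So Lemma \ref{lem:irrational}(1) gives
\begin{equation}\label{eq:P}
\text{if $\rho\in Z$ and $\delta$ is irrational at $\rho$, then } C_\delta(\rho)\subset Z.
\end{equation}

\subsection{Proof of theorem A; step 1}

We show that $Z$ is also stable under some twist flows along loxodromic curves.

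\begin{lem}\label{lem:boundary}
Let $\alpha$ be a non-separating curve contained in a handle $S$. Let $\rho\in Z$. If $\alpha$ is irrational at $\rho$ and the boundary trace $k$ of $S$ is not real, then $C_{\partial S}(\rho)\subset Z$.
\end{lem}

\begin{proof}
The hypotheses imply that $\rho$ is Zariski dense on $S$, so the twists below stay in $X$. The set of $t$ such that $\Phi_{\partial S}^t\rho\in Z$ is closed. It suffices to show that it contains a neighborhood of $0$, because the same argument then shows that it is open.

Use the notation of \S\ref{par:cubic}, with $x$ the trace of $\alpha$ and $y$ the trace of a dual curve $\beta$. By Lemma \ref{lem:cubic}, $y$ takes every value along the twist flow of $\alpha$. This flow commutes with $\Phi_{\partial S}$. So, by (\ref{eq:P}), we may assume that $\beta$ is also irrational at $\rho$. In particular $y\neq0$.

Near $\rho$, let $\Lambda$ be the set on which $x$ and $y$ are real. By (\ref{eq:bracket}), $b=\{x,y\}$ is a non-vanishing holomorphic function of $(x,y,k)$. The fields $\xi=\xi_x/b$ and $\xi'=\xi_y/b$ satisfy
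$$
\xi x=0,\quad \xi y=1,\quad \xi'x=-1,\quad \xi'y=0,\quad \xi k=\xi'k=0.
$$
Their real flows therefore preserve $\Lambda$. Let $Z'$ be the closure of the set of points of $Z\cap\Lambda$ at which both $\alpha$ and $\beta$ are irrational. The $\xi$-trajectory of such a point lies in $Z$ by (\ref{eq:P}), and $\beta$ is irrational along it for a dense set of times. So $Z'$ is invariant under the real flow of $\xi$, and likewise of $\xi'$.

Since $\xi_b=b_x\xi_x+b_y\xi_y+b_k\xi_k$ and $bb_k=2c$, we get
$$
[\xi,\xi']=\frac{b_k}{b^2}\,\xi_k=\frac{2c}{b^3}\,\xi_k,\qquad
[\xi,[\xi,\xi']]=\frac{-3y(x^2-4)}{(x^2-4)(y^2-4)+4(k-2)}\,[\xi,\xi'].
$$
On $\Lambda$, the last coefficient is not real. So these two brackets span the line $\C\,\xi_k$ over $\R$. The orbit of $\rho$ under the flows of $\xi$ and $\xi'$ is an immersed submanifold, to which all their brackets are tangent \cite{Sussmann}. It is contained in $Z'$, and it contains a neighborhood of $\rho$ in $C_{\partial S}(\rho)$.
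\end{proof}

\subsection{Proof of theorem A; step 2}

\begin{lem}\label{lem:span}
Let $\alpha$ be a non-separating curve. At a generic point, $\ker d\tau_\alpha$ is spanned by $\xi_\alpha$ and the fields $\xi_{\partial S}$, where $S$ ranges over the handles containing $\alpha$. Moreover, $\{\tau_\alpha=a\}\cap X_\epsilon$ is irreducible for all but finitely many $a\in\C$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the span of these fields; it is contained in $\ker d\tau_\alpha$. Let $\delta\neq\alpha$ be a curve disjoint from $\alpha$. Using a pseudo-Anosov class of $\Sigma\setminus\alpha$, choose a handle $S\supset\alpha$ whose boundary crosses $\delta$. The images of $S$ under the powers of $T_\delta$ also contain $\alpha$. By Lemmas \ref{lem:cross} and \ref{lem:irrational}(2), $\xi_\delta\in\mathcal S$ on a Zariski dense set, hence generically.

The traces of the curves disjoint from $\alpha$ generate the character ring of $\Sigma\setminus\alpha$. The generic fibers of the restriction to $\Sigma\setminus\alpha$ are the curves $C_\alpha(\rho)$. So the differentials of these traces generically span a hyperplane, and $\mathcal S=\ker d\tau_\alpha$.

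For the last assertion, let $A_1$ be the holonomy of $\alpha$, and project $R_\epsilon$ to $\SL(2,\C)^{2g-2}$ by forgetting $(A_g,B_g)$. The generic fiber is a manifold $M_K$. It is irreducible, since it fibers in orbits of the centralizer of $K$ over an irreducible cubic surface. The fibers of $\tr A_1$ on $\SL(2,\C)^{2g-2}$ are irreducible too. Hence so is the generic fiber of $\tr A_1$ on $R_\epsilon$, and so is its image.
\end{proof}

Choose a non-separating curve $\alpha$ that crosses the curve $\gamma$ of Proposition \ref{pro:open}. By Lemma \ref{lem:cross}, $\tau_\alpha$ takes every value on $W$. Choose $a\in(0,4)$ such that $\alpha$ is irrational on the fiber $F=\{\tau_\alpha=a\}$, $F$ is irreducible, and $F$ meets the Zariski open set on which $d\tau_\alpha\neq0$ and Lemma \ref{lem:span} holds. Denote this intersection by $F^\circ$. It is a connected manifold, dense in $F$.

Let $G$ be the closure in $F^\circ$ of the interior of $Z\cap F^\circ$. It is not empty, because $W$ meets $F^\circ$. By (\ref{eq:P}), it is invariant under the local flow of $\xi_\alpha$. For each handle $S\supset\alpha$, the boundary trace is not constant on $F$, so it is non-real on a dense open subset. By Lemma \ref{lem:boundary}, $G$ is invariant under the local flow of $\xi_{\partial S}$. These fields span the tangent spaces of $F^\circ$, so $G$ is open and closed in $F^\circ$. Thus $F\subset Z$.

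\subsection{Conclusion}

Let $\delta$ be any curve. Choose $\varphi\in\Gamma$ such that $\alpha'=\varphi(\alpha)$ crosses $\delta$. By invariance, $Z$ contains $\{\tau_{\alpha'}=a\}$. Let $\rho$ be a generic point at which $\delta$ is irrational. By Lemma \ref{lem:cross}, $C_\delta(\rho)$ meets $\{\tau_{\alpha'}=a\}$, so $\rho\in Z$ by (\ref{eq:P}). Since $\tau_\delta$ is open, these points are dense in $\{\tau_\delta\in[0,4]\}$. This proves that $\J\cap X_\epsilon\subset Z$.

Conversely, suppose that $\N_\epsilon$ meets a component $U$ of $\F$. By ergodicity, the orbit of some $\rho\in U$ is dense in $\N_\epsilon$. So there is a sequence $\varphi_n\rho$ that tends to a point of $W\cap F$. By Lemma \ref{lem:normal}, a subsequence of $\varphi_n$ converges on $U$ to a map $\psi$ which is a local biholomorphism near $\rho$. The function $\tau_\alpha\circ\psi$ is non-constant and takes the value $a$, which all the $\tau_\alpha\circ\varphi_n$ omit. This contradicts Hurwitz's theorem, and Theorem A is proved. \qed

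%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Least area surfaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The energy}\label{par:energy}

Let $\Teich$ be the Teichm\"uller space of $\Sigma$. For $\rho\in X$ and $Y\in\Teich$, there is a unique $\rho$-equivariant harmonic map $f:\widetilde Y\to\HH^3$ (see \cite{Donaldson,Corlette}). It minimizes the energy $\frac12\int_Y\vert df\vert^2$. The minimum $E(\rho,Y)$ is a smooth $\MCG$-invariant function on $X\times\Teich$ (see \cite{Slegers}). We shall use the following facts.

\begin{itemize}
\item[(E1)] For each $\rho$, the function $E(\rho,\cdot)$ is plurisubharmonic on $\Teich$. This is a theorem of Toledo \cite{Toledo}.
\item[(E2)] The differential $\partial E(\rho,\cdot)$ at $Y$ is a constant multiple of the Hopf differential of $f$. Given a non-zero vector tangent to $\Teich$ at $Y$, the set of $\rho$ for which this differential vanishes on it has empty interior. Indeed, $\chi_\epsilon$ is homeomorphic to an irreducible moduli space of Higgs bundles on $Y$, on which the Hopf differential is the Hitchin map; this map is holomorphic and surjective \cite{Hitchin}.
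\item[(E3)] For every curve $\gamma$, one has $\ell_\gamma(\rho)^2\leq2E(\rho,Y)\,\Ext_Y(\gamma)$, where $\Ext$ is the extremal length. This is the length-area inequality on an annulus around $\gamma$.
\end{itemize}

By Bers' theorem and the collar lemma, each $Y$ has a pants decomposition whose extremal lengths are bounded in terms of $g$, and which contains all sufficiently short geodesics. The extremal length of a curve tends to $0$ with its hyperbolic length. Let us say that a pants decomposition is {\sl $L$-short} for $\rho$ if $\ell_\gamma(\rho)<L$ for all its curves. From (E3) and Mumford's compactness theorem we get:

\begin{lem}\label{lem:thick}
For each $e>0$ there is $L>0$ with the following property. If $E(\rho,Y)\leq e$, then $\rho$ has an $L$-short decomposition. If moreover all the curves in all the $L$-short decompositions of $\rho$ have length at least $\eta>0$, then $Y$ lies in a compact subset of $\Teich/\MCG$ that depends only on $e$ and $\eta$.
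\end{lem}

\subsection{Branch points}

The next result says that least area maps have no true branch point. It is local, and allows branched coverings.

\begin{thm}[Osserman, Gulliver \cite{Osserman,Gulliver}; see also \cite{Micallef-White}]\label{thm:OG}
Let $f$ be a non-constant, weakly conformal, harmonic map from a disk to $\HH^3$. Assume that no compactly supported Lipschitz modification of $f$ has smaller area. Then, near each point, $f=h(z^k)$ for a holomorphic coordinate $z$, an integer $k\geq1$ and a conformal minimal embedding $h$.
\end{thm}

\begin{pro}\label{pro:minimum}
Let $\rho\in X$, and assume that $E(\rho,\cdot)$ attains its minimum at $Y$. Then the harmonic map $f:\widetilde Y\to\HH^3$ has least area among equivariant Lipschitz maps, and one of the following holds:
\begin{itemize}
\item $f$ is an immersion, and $\rho\in X_0$;
\item there is a non-constant holomorphic disk $s\mapsto Y_s$ in $\Teich$, with $Y_0=Y$, on which $E(\rho,\cdot)$ is constant.
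\end{itemize}
\end{pro}

\begin{proof}
By (E2), $f$ is weakly conformal, so its area is $E(\rho,Y)$. Let $f'$ be an equivariant Lipschitz map. Add $\eta$ times a smooth metric to the pull-back of the hyperbolic metric by $f'$. For the resulting conformal structure, the energy of $f'$ is at most the area of this new metric. Letting $\eta\to0$, we see that $f'$ has area at least $E(\rho,Y)$. So $f$ has least area, and Theorem \ref{thm:OG} applies.

The bundle $f^*T\HH^3$ descends to an oriented bundle of rank $3$ on $\Sigma$. It corresponds to a reduction to $\SO(3)$ of the flat $\PSL(2,\C)$-bundle of $\rho$, so its second Stiefel-Whitney class is the obstruction to lifting $\rho$. If $f$ is an immersion, this bundle is $T\Sigma\oplus\R$. As the Euler characteristic of $\Sigma$ is even, the obstruction vanishes.

Otherwise, $f=h(z^k)$ near some point, with $k\geq2$. We may assume that $\{\vert z\vert<2\}$ is an embedded disk in $Y$. For small $s\in\C$, define $Y_s$ by removing $\{\vert z\vert\leq1\}$ from $Y$ and gluing in the disk $\{\vert\zeta\vert<3/2\}$ by
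$$
z=\zeta\,(1+s\zeta^{1-k})^{1/k}.
$$
This is a holomorphic family of marked Riemann surfaces. Replace $f$, equivariantly, by $h(\zeta^k+s\zeta)$ on the new disk. We get a weakly conformal harmonic map $f_s$ on $\widetilde Y_s$. It has the same area as $f$, because it covers the image of $h$ with the same multiplicities. So $E(\rho,Y_s)=E(\rho,Y)$.

If $Y_s$ were constant in $\Teich$, then $f_s$ would be a reparametrization of $f$, by uniqueness of harmonic maps. Its critical values would then lie in a fixed countable set. This is impossible, since the critical values of $\zeta^k+s\zeta$ move with $s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Fatou set}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem B. Let $U$ be a component of $\F$, and let $\Psi$ be the set of limit maps defined in Lemma \ref{lem:normal}.

\subsection{Proof of theorem B; step 1}

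We first exclude very short curves.

\begin{lem}\label{lem:short}
For every $\rho\in U$ and $L>0$, there is $\eta>0$ such that every curve in an $L$-short decomposition of $\rho$ has length at least $\eta$.
\end{lem}

\begin{proof}
Fix a compact neighborhood $V$ of $\rho$ in $U$. The constants below depend only on $V$ and $L$. Let $\gamma$ be a curve of an $L$-short decomposition $P$, with $\ell=\ell_\gamma(\rho)<1$. Cutting $\Sigma$ along the other curves of $P$, we find that $\gamma$ lies in a handle or a four-holed sphere whose boundary traces are bounded in terms of $L$. Let $\delta$ be a dual curve, and use the notation of Lemma \ref{lem:cubic}. By Lemma \ref{lem:cross}, we may assume that $uv\neq0$, after an arbitrarily small perturbation of $\rho$ inside $V$.

We have $\vert x^2-4\vert=4\vert\sinh(\lambda_\gamma/2)\vert^2\geq\ell^2$. So Lemma \ref{lem:cubic} gives a constant $C_1\geq1$ such that
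$$
\vert y_0\vert\leq D\quad\text{and}\quad\vert uv\vert\leq D^2,\qquad\text{where } D=C_1/\ell^2.
$$
Replacing $\delta$ by its image under $T_\gamma^{\pm1}$ preserves $y_0$ and $uv$. It multiplies or divides $\vert u\vert$ by $e^{\iota\ell/2}$, which is strictly between $1$ and $3$. We can therefore assume that $100D\leq\vert u\vert\leq300D$. Then $\vert v\vert\leq D/100$ and $\vert y-u\vert\leq\vert u\vert/50$. From $y=\pm2\cosh(\lambda_\delta/2)$ we deduce
$$
\vert\{\lambda_\gamma,\lambda_\delta\}\vert=\frac{\iota\,\vert u-v\vert}{\vert y^2-4\vert^{1/2}}\geq\frac12
\qquad\text{and}\qquad\ell_\delta\leq2\log(400D).
$$
Lemma \ref{lem:normal}(1) now yields
$$
\frac12\leq2C\,\ell\,\log\left(\frac{400\,C_1}{\ell^2}\right).
$$
The right-hand side tends to $0$ with $\ell$, so $\ell$ is bounded from below.
\end{proof}

\subsection{Proof of theorem B; step 2}

We now obtain a minimum for the energy. The conclusion of Lemma \ref{lem:short} holds with the same $\eta$ on the whole orbit of $\rho$, and hence on its closure in $\chi$. Every curve belongs to a pants decomposition. So all curves are loxodromic at every point of $\psi(U)$, for every $\psi\in\Psi$.

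Such a point is in $X$. Indeed, a point of $\chi\setminus X$ has a representative whose image is finite, diagonal, or in the normalizer of the diagonal group. In the first two cases, separating curves are not loxodromic. In the third case, if the image is not diagonal, one of the standard generators has order $2$. By Lemma \ref{lem:normal}(2), each $\psi\in\Psi$ is thus a local biholomorphism from $U$ into $\F$.

Fix $\rho\in U$ and set $e=\inf_YE(\rho,Y)$. By invariance and continuity, we have $E(\psi(\rho),Y)\geq e$ on $\Psi\times\Teich$. The group $\MCG$ acts on this product by $\varphi\cdot(\psi,Y)=(\varphi\circ\psi,\varphi Y)$. We claim that
$$
\{(\psi,Y)\ \vert\ E(\psi(\rho),Y)\leq e+1\}
$$
is compact modulo $\MCG$. By Lemmas \ref{lem:thick} and \ref{lem:short}, we can bring $Y$ into a fixed compact subset of $\Teich$. By (E3), each length $\ell_\gamma(\psi(\rho))$ is then bounded. So $\psi(\rho)$ stays in a compact subset of $\chi$, and the claim follows from Lemma \ref{lem:normal}(2). Consequently
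$$
\K=\{(\psi,Y)\in\Psi\times\Teich\ \vert\ E(\psi(\rho),Y)=e\}
$$
is non-empty, and is compact modulo $\MCG$.

\subsection{Proof of theorem B; step 3}

It remains to remove the branch points. Fix a closed ball $V\subset U$, and set
$$
\Theta(\psi,Y)=\int_VE(\psi(\sigma),Y)^2\,d\vol(\sigma).
$$
This function is continuous and $\MCG$-invariant. So its restriction to $\K$ attains its maximum at some point $(\psi,Y)$. Apply Proposition \ref{pro:minimum} to $\psi(\rho)$ and $Y$.

Suppose that the second case occurs. Then $(\psi,Y_s)\in\K$ for all $s$. By (E1), each function $h_\sigma(s)=E(\psi(\sigma),Y_s)$ is subharmonic and non-negative, so
$$
\Delta(h_\sigma^2)\geq2\vert\nabla h_\sigma\vert^2.
$$
The function $s\mapsto\Theta(\psi,Y_s)$ is thus subharmonic, and it has a maximum at $s=0$. So it is constant, and $\nabla h_\sigma=0$ for all $\sigma\in V$. Since $\psi(V)$ has non-empty interior and $s\mapsto Y_s$ is not constant, this contradicts (E2).

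Hence $\psi(\rho)$ has an equivariant least area immersion, and lies in $X_0$. It is a point of $\F$ and a limit of points $\varphi_n\rho$. For large $n$ it therefore belongs to the component $\varphi_nU$, and $\varphi_n^{-1}\psi(\rho)$ is the required point of $U$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Recurrence and dense orbits}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A volume estimate}

The following computation is the complex analogue of the integration in Fenchel-Nielsen coordinates used by Mirzakhani \cite{Mirzakhani}.

\begin{lem}\label{lem:volume}
Let $P$ be a pants decomposition and let $L>0$. There is a Borel set $D_{P,L}\subset X$ of finite volume with the following property: almost every $\rho$ for which $P$ is $L$-short is sent into $D_{P,L}$ by a product of Dehn twists along $P$.
\end{lem}

\begin{proof}
Outside a set of measure zero, the $3g-3$ curves of $P$ are loxodromic and the restriction to each pair of pants is irreducible. Consider their complex lengths $\lambda_j\in\C/2\pi i\Z$, with real parts $\ell_j\in(0,L)$. They determine the representation of each pair of pants up to two choices. So a fiber of the map $(\lambda_j)$ is a union of at most $2^{2g-2}$ orbits of the commuting twist flows.

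These are the Hamiltonian flows of the $\lambda_j$. Hence $\vol$ is a constant multiple of the Lebesgue measure in the lengths $\lambda_j$ and the flow times $t_j$. By (\ref{eq:twist}), we may take $t_j$ in a fundamental domain for $2\pi i\Z+\lambda_j\Z$, whose area is $2\pi\ell_j$. The resulting volume is at most a constant times $L^{6g-6}$.
\end{proof}

\subsection{Proof of theorem C}

Let $W$ be a wandering set. There is an integer $r$ such that almost every point belongs to $\varphi W$ for at most $r$ elements $\varphi$. Fix $P$ and $L$, and let $n(\rho)$ be the number of $L$-short decompositions of $\rho$ in the $\MCG$-orbit of $P$. By Lemma \ref{lem:volume},
$$
\int_Wn(\rho)\,d\vol\leq\sum_{\varphi\in\MCG}\vol(\varphi W\cap D_{P,L})\leq r\,\vol(D_{P,L})<\infty.
$$
There are finitely many orbits of pants decompositions, and all curves are loxodromic almost everywhere. So almost every point of $W$ is in $\B$.

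Let $\rho\in\B$. We show that $E(\rho,\cdot)$ is proper. Let $Y_n$ be a sequence with bounded energy. By Lemma \ref{lem:thick}, $Y_n=\varphi_nY_n'$ for a bounded sequence $Y'_n$. Fix two pants decompositions $P$ and $P'$ that together fill $\Sigma$. By (E3), $\varphi_nP$ and $\varphi_nP'$ are $L$-short for some $L$ independent of $n$. So they take finitely many values. The stabilizer of the pair $(P,P')$ is finite, so the $\varphi_n$ take finitely many values, and $Y_n$ is bounded.

The set of minima of $E(\rho,\cdot)$ is thus compact and non-empty. Embed $\Teich$ as a bounded domain of $\C^{3g-3}$, and choose a minimum $Y$ of maximal Euclidean norm. No non-constant holomorphic disk of minima passes through $Y$. By Proposition \ref{pro:minimum}, the harmonic map is a minimal immersion and $\rho\in X_0$.

The induced metric has curvature at most $-1$, so $E(\rho,Y)\leq4\pi(g-1)$ by the Gauss-Bonnet formula. By Lemma \ref{lem:thick}, $\rho$ has an $L$-short decomposition, with $L$ depending only on $g$. Hence finitely many sets $D_{P,L}$ meet almost every orbit in $\B$, and $\B/\MCG$ has finite volume. \qed

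\subsection{Proof of theorem D}

By Theorem B, $X_1\subset\J$. By Theorem A, the open set $\N_1$ is dense in $X_1$, hence in $\chi_1$, and $\Gamma$ acts ergodically on it. If $V$ is a non-empty open subset of $\chi_1$, then $\Gamma\cdot V$ has full measure in $\N_1$, so it is open and dense in $\chi_1$. Intersecting these sets over a countable basis of the topology gives (1). Assertion (2) follows from Theorem C.

Finally, the inclusion $X_1\subset\J$ says that the union of the sets $\{\tau_\gamma\in[0,4]\}$ is dense in $X_1$. Each $\tau_\gamma$ is open, and the values $4\cos^2(\pi\theta)$ with $\theta$ rational are dense in $(0,4)$. This gives (3). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
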